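\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{quest}[theo]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\def\BC{{\mathbb{C}}}
\def\BS{{\mathbb{S}}}
\def\BZ{{\mathbb{Z}}}
\def\CA{{\mathcal{A}}}
\def\CB{{\mathcal{B}}}
\def\CE{{\mathcal{E}}}
\def\CF{{\mathcal{F}}}
\def\CK{{\mathcal{K}}}
\def\CM{{\mathcal{M}}}
\def\CN{{\mathcal{N}}}
\def\CS{{\mathcal{S}}}
\def\Conf{\operatorname{Conf}\nolimits}
\def\Mod{\operatorname{Mod}\nolimits}
\def\St{\operatorname{St}\nolimits}
\def\dist{\operatorname{dist}\nolimits}

\title{Topology of polynomial shift loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The shift locus of degree $d$ is the space of monic centred complex
polynomials of degree $d$ whose critical points all escape to infinity.
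Calegari showed that it is a $K(\pi,1)$ in degrees $3$ and $4$. We prove
that it is a $K(\pi,1)$ in every degree, and that its fundamental group
embeds in the mapping class group of the plane minus a Cantor set. The
proof carries over to dynamics the method by which Bessis treated complex
reflection arrangements.
\end{abstract}

\maketitle

Let $d\geq 2$ and let $f(z)=z^d+a_2z^{d-2}+\dots+a_d$ be a monic centred
complex polynomial. Let $K_f$ be the set of points whose orbit under $f$ is
bounded. The \emph{shift locus} $\CS_d\subset\BC^{d-1}$ consists of those
$f$ for which $K_f$ contains no critical point. It is a connected open set
(see \cite{DP}). For $f\in\CS_d$, the set $K_f$ is a Cantor set, on which
$f$ acts as the one-sided shift on $d$ symbols.

The space $\CS_2$ is the complement of the Mandelbrot set, and has the
homotopy type of a circle. The cubic case, already very intricate, was
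analysed by Branner--Hubbard, \cite{BH}. In any degree,
Blanchard--Devaney--Keen proved that $\pi_1(\CS_d)$ surjects onto the
automorphism group of the shift, \cite{BDK}. More recently, Calegari
described $\CS_d$ as a complex of spaces built from discriminant-like
varieties, \cite{Ca}. He deduced that $\CS_d$ has the homotopy type of a
complex of dimension $d-1$, and that $\CS_3$ and $\CS_4$ are $K(\pi,1)$
spaces. His work leaves the following question, which to our knowledge has
remained open for all $d\geq 5$.

\begin{quest}
Is the shift locus a $K(\pi,1)$ in every degree?
\end{quest}

We answer it positively.

\begin{theo}
\label{main}
For all $d\geq 2$, the space $\CS_d$ is a $K(\pi,1)$.
\end{theo}

The same argument applies to loops. For $f\in\CS_d$, the fixed points are
repelling and $K_f$ contains no critical point, so $f^{n+1}-f^n$ has simple
roots (exponents denote iteration). Taking the set of these roots defines a
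map
$$\kappa_n:\CS_d\longrightarrow\Conf_{d^{n+1}}$$
to a configuration space of points in $\BC$. A loop in $\CS_d$ also moves
the whole of $K_f$. This gives a monodromy morphism to the mapping class
group $\Mod(\BC-K_f)$, which has been studied by Bavard, Calegari, He, Koch
and Walker (see \cite{Ca}).

\begin{theo}
\label{monodromy}
The maps $\kappa_n$ embed $\pi_1(\CS_d)$ in the product of the braid groups
$\pi_1(\Conf_{d^{n+1}})$, $n\geq 0$. The monodromy morphism
$\pi_1(\CS_d,f)\to\Mod(\BC-K_f)$ is injective.
\end{theo}

Hence $\pi_1(\CS_d)$ is residually finite and left-orderable, since braid
groups are. On the way we obtain a statement with no dynamical content,
about complements of unions of translates of the type $A$ discriminant.

\begin{theo}
\label{hurwitz}
Let $Z\subset\BC$ be finite and non-empty. The space of monic centred
polynomials of degree $d$ with no critical value in $Z$ is a $K(\pi,1)$.
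\end{theo}

For $|Z|=1$ this is the theorem of Fadell--Neuwirth, \cite{FN}. The complex
surfaces obtained for $d=3$ are treated in \cite{Ca}.

\subsection*{General strategy}
To handle arrangements without walls or chambers, Bessis, \cite{Be}, uses
the Lyashko--Looijenga morphism, which in type $A$ sends a polynomial to
its critical values. He records the position of these values with respect
to horizontal segments, called tunnels. This produces an open covering
whose pieces are contracted by moving the critical values. Its nerve
consists of chains $c_0\prec\dots\prec c_m\preccurlyeq c_0\delta$ in a
lattice, and is contractible for that reason. We use this method rather
than the theorems of \cite{Be}, and we apply it in two stages.

\subsection*{Branched coverings}
The first stage is static. We prove that the branched coverings between two
planar surfaces, of polynomial type and in a given homotopy class, form a
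weakly contractible space. This remains true if some nested subsurfaces are
required to map into others (Theorem \ref{hprinciple}). Tunnels are used
here. The statement is a relative version, with parameters, of results of
Edmonds, \cite{Ed}, and Gabai--Kazez, \cite{GK}, on deforming maps to
branched coverings; straightening a map along preimages of arcs is a
classical device of that subject. Polynomials with critical values in a
disc or an annulus are studied by Dougherty--McCammond, \cite{DoM}.

\subsection*{Escape sequences}
The second stage is dynamical. The equipotentials of $f\in\CS_d$ cut out a
sequence of subsurfaces, each the preimage of the previous one. Isotopy
classes of such subsurfaces have greatest lower bounds, but there is no
reason for the termwise lower bound of two sequences to come from a
polynomial. We therefore ask only that each subsurface be mapped
\emph{into} the previous one, up to homotopy. This weaker condition is
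stable under lower bounds, and the first stage shows that it is realised by
a weakly contractible space of branched coverings. The shift of indices
takes the place of $\delta$. The contraction we then use is the one
familiar from Garside theory (\cite{Bv}, \cite{CMW}).

\section*{Notations}

We write $\BS^q$ for the $q$-sphere, with $\BS^{-1}=\varnothing$, and
$\Conf_n$ for the space of $n$-element subsets of $\BC$, which is a
$K(\pi,1)$ by \cite{FN}. The Green function of a monic polynomial $f$ is
$G_f=\lim d^{-n}\log^+|f^n|$. Its inverse B\"ottcher map $\psi_f$ is
defined near infinity, is tangent to the identity there, and satisfies
$f(\psi_f(z))=\psi_f(z^d)$ and $G_f(\psi_f(z))=\log|z|$. Both depend
continuously on $f$. See \cite{Mi} for these notions.

\section*{Topological conventions}

Surfaces are oriented. Branched coverings preserve orientation, send
interior to interior and boundary to boundary, and are unramified on the
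boundary. Spaces of continuous maps carry the uniform topology. A space is
\emph{weakly contractible} if every map from $\BS^q$ to it, $q\geq -1$,
extends to the ball; such a space is non-empty. We write $\|X\|$ for the
realisation of a semi-simplicial space $X$. Four standard facts will be
used.

\begin{itemize}
\item[(T1)] Let $(U_p)$ be an open covering of a metrisable space $U$,
indexed by a totally ordered set. The finite intersections form a
semi-simplicial space $U_\bullet$, and $\|U_\bullet\|\to U$ is a homotopy
equivalence (\cite[4G.2]{Hat}).
\item[(T2)] A map of semi-simplicial spaces which is a weak equivalence in
each degree induces a weak equivalence of realisations. If $\CN$ is a
simplicial set, the map from $\|\CN\|$ to the usual realisation $|\CN|$ is
a homotopy equivalence (\cite{ERW}).
\item[(T3)] In a compact surface, consider the space of proper topological
embeddings of a finite disjoint union of arcs, with fixed endpoints. The
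embeddings near a given one are its images under homeomorphisms which are
isotopic to the identity relative to the boundary and can be chosen
continuously (\cite{Ya}). The path components of this space are open and
weakly contractible. (This follows from \cite{Ya} and \cite{Ham}, since
cutting along arcs induces an injection of mapping class groups; the smooth
version is in \cite{Gr}.)
\item[(T4)] The same holds, with diffeomorphisms supported in the interior,
for the space of smooth closed $1$-submanifolds of the interior of a
compact planar surface, none of whose components bounds a disc
(\cite{Gr}). Here the topology is the smooth one.
\end{itemize}

\section{Holed discs and exteriors}

A \emph{holed disc} is a closed disc $\Sigma$ from which one has removed
the interiors of finitely many (at least one) disjoint closed discs lying
in its interior. Its boundary consists of the \emph{outer circle} and the
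\emph{inner circles}. Fundamental groups are based on the outer circle.

\begin{defi}
An \emph{exterior} of $\Sigma$ is a compact connected smooth subsurface $E$
which contains a neighbourhood of the outer circle, misses the inner
circles, and is such that each component of $\Sigma-E$ contains an inner
circle. These components are the \emph{holes} of $E$. The \emph{class}
$[E]$ is the subgroup $\pi_1(E)$ of $\pi_1(\Sigma)$.
\end{defi}

The condition on holes says that $\pi_1(E)\to\pi_1(\Sigma)$ is injective.
We write $E^\circ$ for the interior of $E$ relative to $\Sigma$ (it
contains the outer circle), and $E\Subset E'$ for $E\subset E'^\circ$. The
set $\CE(\Sigma)$ of classes is ordered by inclusion, written $\leq$. Its
least element $o$ is generated by the outer circle.

\begin{prop}
\label{lattice}
Assume that $\Sigma$ has at least two inner circles.
\begin{itemize}
\item[(i)] The intersection of two classes is a class.
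\item[(ii)] Let $x_1\leq\dots\leq x_n$ be classes. The space of tuples of
exteriors $E_1\Subset\dots\Subset E_n$ with $[E_l]=x_l$ is weakly
contractible.
\end{itemize}
\end{prop}

\begin{proof}
Remove open collars of the inner circles, and give the remaining surface a
hyperbolic metric with geodesic boundary. The \emph{core} of an exterior
$E$ is the outer circle if $E$ is an annulus. Otherwise it is the
subsurface bounded by the geodesics isotopic to the boundary curves of $E$.
In the universal cover, the lift of the core through the basepoint is the
convex hull of the limit set of $[E]$, and its stabiliser is $[E]$. Thus
the core depends only on $[E]$, and increases with $[E]$. Moreover $E$ is
isotopic in $\Sigma$ to a regular neighbourhood of its core.

(i) The intersection of two such convex lifts is convex. It is therefore a
simply connected lift of $Y$, the component of the intersection of the two
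cores which contains the outer circle. So $\pi_1(Y)$ injects in
$\pi_1(\Sigma)$. It lies in both classes, and it contains their
intersection, which stabilises this lift. A regular neighbourhood of $Y$ is
the required exterior.

(ii) Regular neighbourhoods of the cores, of increasing widths, provide one
tuple. The class $x_l$ determines the isotopy classes of the boundary
curves of $E_l$, and nesting determines the order in which parallel curves
occur. Hence any two tuples are isotopic (\cite[Chapters 1 and 2]{FM}), and
(T4) applies.
\end{proof}

By (ii), if $[E]\leq[E']$, the inner circles in any one hole of $E'$ all
lie in a single hole of $E$.

\section{Tunnels and spaces of branched coverings}

Let $F_0:\Sigma\to T$ be a branched covering between holed discs, such that
the preimage of the outer circle is the outer circle. Let
$\varphi:\pi_1(\Sigma)\to\pi_1(T)$ be the induced morphism. Let $\CM$ be
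the space of continuous maps homotopic to $F_0$ relative to
$\partial\Sigma$, and let $\CB\subset\CM$ be the subspace of branched
coverings.

Let $n\geq0$. Fix exteriors $A_1\subset\dots\subset A_n$ of $\Sigma$ and
exteriors $B_1,\dots,B_n$ of $T$ such that, for each $l$, either
$B_l=B_{l+1}$ or $B_l\Subset B_{l+1}$. Assume that
$$\varphi([A_l])\subset[B_l]\quad\text{for all }l.$$
Let $\CM(A,B)\subset\CM$ and $\CB(A,B)\subset\CB$ be the subspaces of maps
sending each $A_l$ into $B_l^\circ$. The whole section goes towards the
following result.

\begin{theo}
\label{hprinciple}
The space $\CB(A,B)$ is weakly contractible.
\end{theo}

For arbitrary maps, the corresponding statement is a matter of convexity.

\begin{lemma}
\label{convex}
The space $\CM(A,B)$ is non-empty and contractible.
\end{lemma}

\begin{proof}
Suppose that $g\in\CM$ satisfies the first $l-1$ constraints. The
restriction of $g$ to $A_l$ lifts to the cover of $T$ with group $[B_l]$.
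This cover contains a copy of $B_l^\circ$, whose inclusion is a homotopy
equivalence, and the lift sends $A_{l-1}$ (the outer circle if $l=1$) into
that copy. So $g|_{A_l}$ can be deformed into $B_l^\circ$ relative to
$A_{l-1}$. Extend the deformation to $\Sigma$, keeping it stationary on the
inner circles. By induction, $\CM(A,B)\neq\varnothing$.

Cut $T$ along the boundary curves of the $B_l$. No piece is a disc. Give
the annuli flat metrics and the other pieces hyperbolic metrics, with
geodesic boundary circles of length $1$. The universal cover of $T$ is then
CAT(0), and the lifts of the $B_l^\circ$ are convex. Two elements of
$\CM(A,B)$ have $\varphi$-equivariant lifts which agree over
$\partial\Sigma$. Both send the based lift of $A_l$ into the based lift of
$B_l^\circ$. The geodesic homotopy between them thus descends to a path in
$\CM(A,B)$, which depends continuously on its endpoints.
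\end{proof}

Number the inner circles of $T$ from $1$ to $w$, so that each hole of each
$B_l$ contains consecutive ones. Systems of disjoint circles in a disc are
classified up to homeomorphism by their nesting. We may therefore assume
that, in coordinates $(x,y)$,
$$T=[0,w+1]\times[-2,2]\;-\;
\bigcup_{i=1}^w\,(i-\tfrac14,i+\tfrac14)\times(-1,1),$$
and that the holes of $B_l$ are the traces on $T$ of rectangles
$$(i-\alpha_l,j+\alpha_l)\times(-\beta_l,\beta_l),\qquad
1\leq i\leq j\leq w,$$
with $\frac14<\alpha_l<\frac12$ and $1<\beta_l<2$.

\begin{defi}
A \emph{corridor} is one of the $w+1$ components of $T\cap\{|y|<1\}$. A
\emph{tunnel} of height $p\in(-1,1)$ is the intersection of a corridor with
the line $y=p$. A corridor, and each tunnel in it, is \emph{$l$-deep} if
the corridor lies in a hole of $B_l$.
\end{defi}

Let $P\subset(-1,1)$ be finite and non-empty, and let $L_P$ be the union of
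the tunnels with height in $P$. We define two spaces:
\begin{itemize}
\item $U_P$ is the set of $F\in\CB(A,B)$ with no critical value on $L_P$;
\item $U'_P$ is the set of $F\in\CB$ with no critical value on $L_P$ and
such that, for all $l$, $F(A_l)$ misses the $l$-deep tunnels of $L_P$.
\end{itemize}
If a small disc or half-disc of $T$ is evenly covered by $F$, a degree
count shows that a slightly smaller one is evenly covered by all branched
coverings near $F$, with nearby inverse branches. Hence the $U_{\{p\}}$
form an open covering of $\CB(A,B)$, whose finite intersections are the
$U_P$.

\begin{lemma}
\label{push}
The inclusion $U_P\subset U'_P$ is a weak equivalence.
\end{lemma}

\begin{proof}
Let $J=[\min P,\max P]$, and let $\bar y$ be the point of $J$ nearest to
$y$. Consider the flow $\Phi_t$ of the Lipschitz vector field
$$\dist((x,y),\partial T)\cdot(\sin 2\pi x,\;y-\bar y).$$
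It fixes $\partial T$ and preserves each tunnel of $L_P$. Along a
trajectory, $x$ moves away from the nearest integer towards a half-integer,
and $y$ moves away from $J$. So $\Phi_t(B_l^\circ)\subset B_l^\circ$ for
$t\geq0$, and composition with $\Phi_t$ preserves both $U_P$ and $U'_P$.

Consider a trajectory which starts off the inner circles and never enters
$B_l^\circ$. By monotonicity it converges to a zero of the field, and it
does not approach the inner circles. It therefore lies in
$Q\cap\{y\in J\}$ for some $l$-deep corridor $Q$.

Let $F\in U'_P$. The set $F(A_l)$ misses the inner circles. It also misses
each such $Q\cap\{y\in J\}$, because it is connected, contains the outer
circle, and avoids the tunnels which form the frontier of this set. So
$F(A_l)$ is covered by the increasing open sets $\Phi_t^{-1}(B_l^\circ)$.
It follows that the flow carries every compact subset of $U'_P$ into $U_P$.
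\end{proof}

\begin{defi}
A \emph{label} over $P$ is a system of disjoint proper arcs in $\Sigma$, as
follows. For each tunnel $\theta$ of $L_P$, and each point of
$\partial\Sigma$ over the left end of $\theta$, there is one arc. It is
parametrised by $\theta$, and joins this point to a point over the right
end of $\theta$. If $\theta$ is $l$-deep, the arc misses $A_l$.

A label is \emph{realisable} if some map in $\CM$ restricts, on each arc,
to the inverse of its parametrisation.
\end{defi}

Let $\CA_P$ be the space of labels. Lifting tunnels defines a continuous
map $\lambda:U'_P\to\CA_P$.

\begin{lemma}
\label{labels}
The path components of $\CA_P$ are open and weakly contractible. The
realisable labels form a union of components, and $\lambda$ is a weak
equivalence onto this union.
\end{lemma}

\begin{proof}
Components are open by (T3). The \emph{depth} of an arc is the largest $l$
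for which its tunnel is $l$-deep, or $0$ if there is none; put
$A_0=\varnothing$. Choose the arcs one at a time, by decreasing depth. When
an arc of depth $l$ is added, the previous ones lie in $\Sigma-A_l$. By
(T3), applied in the closure of $\Sigma-A_l$, forgetting the new arc is a
locally trivial map. Its fibre is a space of arcs in that surface cut along
the previous arcs, so its components are weakly contractible. The first
claim follows by induction.

By (T3) again, realisability is locally constant, and precomposition with
homeomorphisms makes $\lambda$ locally trivial. It remains to see that the
fibre over a realisable label is non-empty and contractible.

Let $g\in\CM$ realise the label. Cut $\Sigma$ along the arcs and $T$ along
$L_P$. The pieces of $T$ are discs. Since $F_0$ preserves boundary
orientations, $g$ maps each boundary circle $\gamma$ of a piece of $\Sigma$
onto the boundary of a piece of $T$, by an orientation-preserving covering.
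In particular $g(\gamma)$ is null-homotopic in $T$.

A simple closed curve in $\Sigma$ is homologous, up to sign, to the sum of
the inner circles it encloses. These map to positive multiples of inner
circles of $T$, which form a basis of $H_1(T)$. So $\gamma$, pushed
slightly into its piece, encloses no inner circle and bounds a disc in
$\Sigma$. This disc meets no arc, since all arcs reach $\partial\Sigma$.
Hence every piece of $\Sigma$ is a disc.

Choose on each piece a branched covering onto the corresponding piece of
$T$, agreeing with $g$ on the boundary. These maps glue to a branched
covering of $T$. It is homotopic to $g$ relative to $\partial\Sigma$,
because $\pi_2(T)=0$. So the fibre is a product of spaces of branched
coverings $F$ of the unit disc with boundary values $z^e$. Each factor is
contracted by bringing the critical values together: for $t$ going from $1$
to $0$, take the map equal to $t^eF(z/t)$ for $|z|<t$ and to $z^e$
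elsewhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hprinciple}]
Let $\CK$ be the semi-simplicial set whose $m$-simplices are the realisable
components of the spaces $\CA_P$ with $|P|=m+1$. By (T1), (T2) and Lemmas
\ref{push} and \ref{labels}, we have weak equivalences
$$\CB(A,B)\longleftarrow\|U_\bullet\|\longrightarrow\|\CK\|.$$
Let $(g_u)_{u\in\BS^q}$, $q\geq-1$, be a continuous family in $\CB(A,B)$.
It suffices to lift it to $\|U_\bullet\|$ in such a way that its image in
$\|\CK\|$ extends to the ball.

By Lemma \ref{convex}, the family extends to a family $(g_u)$ in
$\CM(A,B)$, indexed by the ball. By the Riemann--Hurwitz formula, elements
of $\CB$ have at most $e$ critical values, for some fixed $e$. Let
$0<\varepsilon<1/(e+1)$. Triangulate $\Sigma$ so that $y\circ F_0$ is
affine on boundary edges. Let $\eta_u$ be the piecewise affine function
which agrees with $y\circ g_u$ at the vertices. After subdividing, we have
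$|\eta_u-y\circ g_u|<\varepsilon$ for all $u$.

For $|p|<1-\varepsilon$, let $O_p$ be the set of points $u$ of the ball
such that:
\begin{itemize}
\item $\eta_u$ does not take the value $p$ at a vertex;
\item if $u\in\BS^q$, then $g_u$ has no critical value in the band
$|y-p|\leq\varepsilon$.
\end{itemize}
These sets are open, and they cover the ball by the choice of
$\varepsilon$.

Let $u\in\bigcap_{p\in P}O_p$. Then $\eta_u^{-1}(P)$ is a compact
$1$-manifold, whose boundary is the preimage under $F_0$ of the set of ends
of tunnels of $L_P$. Discard its closed components. Each remaining arc is
mapped by $g_u$ into a single corridor, so it misses $A_l$ if this corridor
is $l$-deep. Along the oriented boundary of $\Sigma$, the function $\eta_u$
increases at one end of the arc and decreases at the other. Hence the two
ends lie over opposite ends of a tunnel. After parametrisation, the arcs
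thus form a label. It is realisable, since on each arc $g_u$ is homotopic,
within the corridor and with fixed ends, to a homeomorphism onto the
tunnel.

We obtain a simplex $\sigma(u,P)$ of $\CK$. It is locally constant in $u$,
and compatible with passing to subsets of $P$.

For $u\in\BS^q$, we claim that $\sigma(u,P)$ is the component of
$\lambda(g_u)$. The union of the bands $|y-p|\leq\varepsilon$, $p\in P$,
contains no critical value. Its preimage under $g_u$ is therefore a
disjoint union of rectangles, and those over $l$-deep corridors miss $A_l$.
Both labels consist of disjoint arcs crossing these rectangles, with the
same ends. They are thus isotopic within the rectangles.

A finite partition of unity subordinate to $(O_p)$ now gives a map from the
ball to $\|\CK\|$. It also gives a lift of $(g_u)_{u\in\BS^q}$ to
$\|U_\bullet\|$. By the claim, the first map extends the image of the
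second.
\end{proof}

\section{Straightening}

Fix $R>1$. Let $\CF$ be the space of branched coverings $F:\BC\to\BC$ of
degree $d$ such that $F(z)=z^d$ for $|z|\geq R$, and such that the orbits
of all critical points tend to infinity. For $F\in\CF$, the set
$$\Omega_F:=\bigcup_{n\geq0}F^{-n}(\{|z|>R\})$$
is an increasing union of connected open sets. It has a unique complex
structure which is standard on $\{|z|>R\}$ and makes $F$ holomorphic.

\begin{prop}
\label{straight}
For each $F\in\CF$, there is a unique monic centred polynomial $\St(F)$
whose restriction to its basin of infinity is conjugate to $F|_{\Omega_F}$
by a conformal isomorphism tangent to the identity at infinity. This
defines a continuous map $\St:\CF\to\CS_d$.
\end{prop}

Recovering a polynomial from its basin is a standard construction
(\cite{BH}, \cite{DM}, \cite{DP}). We give the proof because we need
continuity for the uniform topology.

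\begin{proof}
On $\Omega_F$, put $G=\lim d^{-n}\log^+|F^n|$. Choose $\varepsilon>0$
smaller than $G(c)$ for all critical points $c$ of $F$, and
$\varepsilon'\in(\varepsilon/d,\varepsilon)$, so that
$[\varepsilon',\varepsilon]$ contains no number $G(c)/d^n$. The complement
in $\BC$ of $\{G\geq\varepsilon/d^n\}$ is a finite union of discs, and $F$
maps each disc of level $n+1$ homeomorphically onto a disc of level $n$.
The components of $\{\varepsilon'/d^n<G<\varepsilon/d^n\}$ are collars of
these discs. They are isomorphic to collars of level $0$, so their moduli
are bounded below.

The planar surface $\Omega_F$ has a conformal embedding $h$ in $\BC$ with
$h(z)=z+O(1)$. Every point of $K=\BC-h(\Omega_F)$ is surrounded by one
collar of each level, and the sum of their moduli diverges. By
\cite[Theorem 2.16]{McM}, this implies that $K$ is totally disconnected and
has absolute area zero. Such a set is removable for holomorphic functions
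with finite Dirichlet integral (\cite{AB}), in particular for bounded
injective ones. So $h$ is unique up to translation, and $hFh^{-1}$, which
is bounded and injective near each point of $K$, extends to a monic
polynomial. Exactly one translation makes it centred. Its $d-1$ critical
points lie in its basin $h(\Omega_F)$.

Let now $F_n\to F$ in $\CF$, and put $f_n=\St(F_n)$, with conjugacies
$h_n$. The critical points of $f_n$ satisfy $G_{f_n}\leq\log R$, and this
condition defines a compact set of monic centred polynomials (\cite{BH}).
It suffices to show that, if $f_n\to f$, then $f=\St(F)$.

On a fixed set $V=\{|z|>R'\}$, we have $h_n=\psi_{f_n}\to\psi_f$. Hence
$f_n^j\circ h_n=h_n\circ F_n^j$ converges locally uniformly on $F^{-j}(V)$.
The preimage of a disc of radius $\rho$ under a monic polynomial of degree
$D$ is covered by $D$ discs of radius $\rho^{1/D}$, so its components are
small when $\rho$ is small. The $h_n$ are therefore locally bounded and
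equicontinuous on $\Omega_F$.

A limit $h$ of a subsequence satisfies $f\circ h=h\circ F$, and
$f^j\circ h=\psi_f\circ F^j$ on $F^{-j}(V)$. So $h$ is holomorphic, and it
maps $F^{-j}(V)$ properly to $f^{-j}(\psi_f(V))$. Comparing degrees shows
that this map has degree $1$. Thus $h$ is a conformal conjugacy onto the
basin of $f$, and $f=\St(F)$.
\end{proof}

\section{Spheres of polynomials}
\label{sectionspheres}

Theorems \ref{main} and \ref{monodromy} will both be deduced from the
following statement.

\begin{theo}
\label{spheres}
Let $q\geq1$, and let $s\mapsto f_s$ be a continuous map $\BS^q\to\CS_d$.
Assume that $s\mapsto\kappa_n(f_s)$ is null-homotopic for all $n$. Then
$s\mapsto f_s$ is null-homotopic.
\end{theo}

In this section, we transport the $f_s$ to a fixed pair of holed discs. The
proof is completed in the next one.

\subsection*{Constants}
Take $R>1$ large. Then all $K_{f_s}$ lie in $\{|z|<R/2\}$. Since
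$\psi_{f_s}(z)=z+O(1/z)$ uniformly in $s$, a cut-off function provides a
continuous family of diffeomorphisms of $\BC$, equal to $\psi_{f_s}$ for
$|z|\geq R$ and to the identity for $|z|\leq R/2$. Define the \emph{level}
of a point $z$, with respect to $f_s$, as
$$-2\log_d\big(G_{f_s}(z)/\log R\big)\in(-\infty,+\infty].$$
Applying $f_s$ lowers the level by $2$.

Choose non-empty connected open sets $O_1,\dots,O_b$ covering $\BS^q$, and
numbers $0<t_1<\dots<t_b<1$, such that for $s\in O_i$ no critical point of
$f_s$ has its level in $t_i+\BZ$. This is possible because, near each $s$,
a whole interval of values of $t_i$ is suitable. Let $r\geq1$ be an integer
larger than the levels of all critical points of all the $f_s$. Set
$$k:=r+b,\qquad N:=r+2b.$$

\subsection*{Markings}
Put $Z_s=\kappa_N(f_s)$ and $Z'_s=\kappa_{N+1}(f_s)$, so that
$Z_s\subset Z'_s=f_s^{-1}(Z_s)$. Since $s\mapsto Z'_s$ is null-homotopic,
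isotopy extension gives a continuous family of diffeomorphisms, supported
in $\{|z|<R/2\}$, which carry a fixed set $Z'$ to $Z'_s$ and are
translations near its points. Composing with the previous family, we get
diffeomorphisms $h_s$ with $h_s(Z')=Z'_s$ and $h_s=\psi_{f_s}$ for
$|z|\geq R$. Set
$$F_s:=h_s^{-1}f_sh_s\in\CF.$$
Then $\St(F_s)=f_s$. Since $\BS^q$ is connected, the subset
$Z=h_s^{-1}(Z_s)$ of $Z'$ and the map $F_s:Z'\to Z$ do not depend on $s$.

Let $\tau_s(z)$ be the level of $h_s(z)$. We have $\tau_s(z)\leq0$ exactly
when $|z|\geq R$. Let $s\in O_i$ and $0\leq j\leq N$. The critical points
of $G_{f_s}$ outside $K_{f_s}$ are the critical points of $f_s$ and their
iterated preimages, so $t_i+j$ is a regular value of $\tau_s$. The set
$\{\tau_s>t_i+j\}$ is a finite union of discs with disjoint closures, and:
\begin{itemize}
\item[(A)] each of these discs meets $Z$, because $F_s^N$ maps it onto a
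disc containing all the fixed points;
\item[(B)] if $j=r$, the map $Z'\to Z$ is injective on the part of $Z'$ in
each disc, because the disc contains no critical point and is mapped
properly onto a disc.
\end{itemize}

We next make $F_s$ independent of $s$ near $Z'$. Choose disjoint small
round discs $W_z$ around the points $z\in Z'$ on which, for all $s$, the
map $F_s$ is holomorphic and injective and $\tau_s>N+1$. Choose much
smaller concentric closed discs $D_z$, all of the same radius. Composing
the translation $D_z\to D_{F_s(z)}$ with the inverse of $F_s|_{W_z}$ gives
a family of embeddings $D_z\to W_z$ fixing $z$.

The homotopy class of this family is determined by that of the derivative
$s\mapsto F'_s(z)\in\BC^\times$. We have
$$F'_s(z)=f'_s(h_s(z))=\prod_{z'}\big(h_s(z)-h_s(z')\big),$$
where $z'$ runs over the other points of $Z'$ with the same image as $z$.
Each factor is null-homotopic, because $s\mapsto Z'_s$ is. So the family of
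embeddings is homotopic to the inclusion. By isotopy extension, we may
precompose the $F_s$ with diffeomorphisms supported in the $W_z$, forming a
family homotopic to the identity, so that $F_s$ becomes a translation on
each $D_z$.

This deformation takes place in $\CF$, since it does not affect the
critical orbits. It changes nothing on $\{\tau_s\leq N+1\}$ or on $Z'$. We
keep the notation $F_s$ for the new maps. By Proposition \ref{straight},
\emph{it suffices to prove that $s\mapsto F_s$ is null-homotopic in $\CF$.}

\subsection*{Equipotentials}
Consider the holed discs
$$\Sigma:=\{|z|\leq R\}-\bigcup_{z\in Z'}\operatorname{int}D_z,\qquad
T:=\{|z|\leq R^d\}-\bigcup_{z\in Z}\operatorname{int}D_z,$$
with basepoints $R$ and $R^d$. The $F_s$ restrict to branched coverings
$\Sigma\to T$, which are homotopic relative to $\partial\Sigma$. They thus
define a single morphism $\varphi$ and a single space $\CB$, as in Section
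2. We extend each $F\in\CB$ to $\BC$, using the common values of the $F_s$
outside $\Sigma$.

The inclusion $\Sigma\subset T$ and the segment $[R,R^d]$ give a second
morphism $\iota:\pi_1(\Sigma)\to\pi_1(T)$. If $E$ is an exterior of
$\Sigma$, put $\widehat E:=E\cup\{R\leq|z|\leq R^d\}$.

For $s\in O_i$ and $0\leq j\leq N$, the set
$$E^i_j(s):=\{0\leq\tau_s\leq t_i+j\}$$
is an exterior of $\Sigma$. It varies continuously with $s$, so its class
$x^i_j$ is constant on $O_i$. As $F_s$ lowers levels by $2$, we have
\begin{equation}
\label{lyapunov}
F_s(E^i_j(s))\subset\widehat E^i_{j-1}(s)^\circ,\qquad\text{hence}\qquad
\varphi(x^i_j)\subset\iota(x^i_{j-1}).
\end{equation}
Here and below, any class with a negative lower index is $o$, and any
$\widehat E$ with lower index $-1$ is the annulus $\{R\leq|z|\leq R^d\}$.

We single out the sequence $c_j:=x^1_j$, for $j\leq N$.

\begin{lemma}
\label{compare}
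\begin{itemize}
\item[(i)] For all $i$ and all $0\leq j\leq k$, we have
$c_{j-b}\leq x^i_j\leq c_{j+b}$.
\item[(ii)] If $[E]\leq c_N$, then $\widehat E$ is an exterior of $T$, of
class $\iota([E])$. The morphism $\iota$ is injective on $c_N$.
\end{itemize}
\end{lemma}

\begin{proof}
If $O_i$ meets $O_{i'}$, then $x^i_j\leq x^{i'}_{j+1}$ for $j<N$. Any two
of the sets $O_i$ are joined by a chain of fewer than $b$ such overlaps.
This gives (i). By (A), each hole of $E^1_N(s)$ surrounds a point of $Z$.
The same then holds for every exterior of smaller class, and (ii) follows.
\end{proof}

\section{The complex of escape sequences}

The notations of Section \ref{sectionspheres} remain in force.

\begin{defi}
An \emph{escape sequence} is a sequence $x=(x_0\leq\dots\leq x_k)$ in
$\CE(\Sigma)$ such that
$$c_r\leq x_k\leq c_N\qquad\text{and}\qquad
\varphi(x_j)\subset\iota(x_{j-1})\quad(0\leq j\leq k).$$
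We denote by $\CN$ the simplicial set whose $m$-simplices are the tuples
$(v^0,\dots,v^m)$ of escape sequences such that
$$v^0_0\leq\dots\leq v^m_0\leq v^0_1\leq\dots\leq v^m_1\leq\dots\leq
v^0_k\leq\dots\leq v^m_k.$$
\end{defi}

Thus a simplex is a chain whose last term is bounded by the shift of its
first term.

Let $X_m$ be the space of pairs consisting of a map $F\in\CB$ and of
exteriors
$$E^0_0\Subset\dots\Subset E^m_0\Subset E^0_1\Subset\dots\Subset E^m_k,$$
such that the classes $[E^i_j]$ form an $m$-simplex of $\CN$ and
$F(E^i_j)\subset(\widehat E^i_{j-1})^\circ$ for all $i$ and $j$. Forgetting
the exteriors with a given upper index makes $X$ a semi-simplicial space.

\begin{prop}
\label{nerve}
Taking classes induces a weak equivalence $\|X\|\to|\CN|$.
\end{prop}

\begin{proof}
Classes are locally constant. By (T2), it suffices to show that the part of
$X_m$ lying over a given simplex is weakly contractible. Project it to the
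space of nested exteriors with the given classes, which is weakly
contractible by Proposition \ref{lattice} (ii). This projection is locally
trivial: extend the diffeomorphisms of (T4) by the identity outside
$\Sigma$, and use them to conjugate $F$.

The fibre is $\CB(A,B)$, where $A$ lists the $E^i_j$ in increasing order
and $B$ lists the corresponding $\widehat E^i_{j-1}$. By Lemma
\ref{compare} (ii) and the definition of escape sequences, Theorem
\ref{hprinciple} applies.
\end{proof}

\begin{lemma}
\label{escape}
If $(F,E_0,\dots,E_k)\in X_0$, then $F\in\CF$. Hence forgetting the
exteriors defines a continuous map $\|X\|\to\CF$.
\end{lemma}

\begin{proof}
Let $C_j=E_j\cup\{|z|\geq R\}$. We have $F(C_j)\subset C_{j-1}$ for
$j\geq1$, and $F(C_0)\subset\{|z|>R\}$. So all points of $C_{k-1}$ escape,
and it is enough to show that $C_{k-1}$ contains the critical values.

Let $H$ be a component of $\BC-C_{k-1}$. By Lemma \ref{compare} (ii), it
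contains a point $z\in Z$. This point is not a critical value, and its
preimages lie in $Z'$. A component $H'$ of $F^{-1}(H)$ lies in a component
of $\BC-C_k$. Since $[E_k]\geq c_r$, property (B) shows that $H'$ contains
at most one preimage of $z$. So the proper map $H'\to H$ has degree $1$,
and $H$ contains no critical value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spheres}]
By \eqref{lyapunov} and Lemma \ref{compare} (i), each
$x^i=(x^i_0,\dots,x^i_k)$ is an escape sequence. If $i_0<\dots<i_m$ and
$s\in O_{i_0}\cap\dots\cap O_{i_m}$, then $F_s$ and the exteriors
$E^{i_0}_j(s),\dots,E^{i_m}_j(s)$, for $0\leq j\leq k$, define a point of
$X_m$. A partition of unity subordinate to $(O_i)$ therefore lifts
$s\mapsto F_s$ to a map $\BS^q\to\|X\|$. By Proposition \ref{nerve} and
Lemma \ref{escape}, it suffices to show that the image of this map in
$|\CN|$ is null-homotopic.

This image factors through the nerve $\mathcal O$ of $(O_i)$, an ordered
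simplicial complex, by means of the simplicial map $i\mapsto x^i$. For each
integer $\nu$ with $-b\leq\nu\leq b$, define a sequence $\rho_\nu(i)$ by
$$\rho_\nu(i)_j:=x^i_j\cap c_{j+\nu}\qquad(0\leq j\leq k).$$

We check that $\rho_\nu(i)$ is an escape sequence. Its terms are classes by
Proposition \ref{lattice} (i), and they increase with $j$. The last one
lies between $c_r$ and $c_N$, since $x^i_k$ and $c_{k+\nu}$ both do.
Finally, by \eqref{lyapunov} and the injectivity of $\iota$ on $c_N$,
$$\varphi(x^i_j\cap c_{j+\nu})\subset
\iota(x^i_{j-1})\cap\iota(c_{j-1+\nu})
=\iota(x^i_{j-1}\cap c_{j-1+\nu}).$$

Let $i_0<\dots<i_m$ be a simplex of $\mathcal O$, and let $\nu<b$. For
$j<k$, the inequality $x^{i_m}_j\leq x^{i_0}_{j+1}$ gives
$\rho_{\nu+1}(i_m)_j\leq\rho_\nu(i_0)_{j+1}$. Hence, for each $l$, the
tuple
$$\big(\rho_\nu(i_0),\dots,\rho_\nu(i_l),
\rho_{\nu+1}(i_l),\dots,\rho_{\nu+1}(i_m)\big)$$
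is a simplex of $\CN$. This shows that $\rho_\nu$ and $\rho_{\nu+1}$ are
simplicial maps $\mathcal O\to\CN$, and provides a simplicial homotopy
between them.

By Lemma \ref{compare} (i), the map $\rho_b$ is $i\mapsto x^i$, whereas
$\rho_{-b}$ is constant, with value $(c_{j-b})_{0\leq j\leq k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Configuration spaces are $K(\pi,1)$ spaces, so the hypothesis of Theorem
\ref{spheres} always holds when $q\geq2$.
\end{proof}

\section{Monodromy and translates of the discriminant}

\begin{proof}[Proof of Theorem \ref{monodromy}]
The first statement is the case $q=1$ of Theorem \ref{spheres}.

Consider a loop $(f_s)$ whose monodromy in $\Mod(\BC-K_f)$ is trivial. For
each $n$, the braid traced by $\kappa_n(f_s)$ is trivial in the mapping
class group of the punctured plane, so it is a power of the full twist. The
exponent $e$ is the winding number of the difference of any two strands. It
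does not depend on $n$, because $\kappa_n(f_s)\subset\kappa_{n+1}(f_s)$.

Let $z_s$ and $w_s$ be two distinct fixed points of $f_s$, followed along
the loop. We have
$$z_s-w_s=f_s(z_s)-w_s=\prod_{w'\in f_s^{-1}(w_s)}(z_s-w').$$
Taking winding numbers gives $e=de$, so $e=0$. All the braids are trivial,
and by the first statement so is the loop.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hurwitz}]
The space is a non-empty Zariski open subset of $\BC^{d-1}$, so it is
connected. Let $(p_s)$ be a family in it, indexed by $\BS^q$ with $q\geq2$.
The map $s\mapsto p_s^{-1}(Z)$ is null-homotopic in $\Conf_{d|Z|}$. We
repeat the marking procedure of Section \ref{sectionspheres} in the source
only, with the inverse of $p_s^{1/d}$ in place of $\psi_{f_s}$. This gives
diffeomorphisms $h_s$ such that the maps $F_s=p_s\circ h_s$ are equal to
$z^d$ for $|z|\geq R$, and to fixed translations over small discs around
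the points of $Z$. By Theorem \ref{hprinciple} with $n=0$, the family
$(F_s)$ is null-homotopic among branched coverings with these two
properties.

By uniformisation, such a covering factors uniquely as $F=p\circ h$, where
$p$ is a monic centred polynomial and $h$ is a homeomorphism with
$h(z)=z+O(1)$. The polynomial $p$ has the same critical values as $F$, so
none of them is in $Z$. It remains to check that $p$ depends continuously
on $F$.

Let $F_n=p_n\circ h_n$ converge to $F$. The critical values of the $p_n$
are bounded, and the Lyashko--Looijenga morphism is proper (\cite{Lo}), so
the $p_n$ are bounded. As in the proof of Proposition \ref{straight}, the
$h_n$ are locally bounded and equicontinuous. Any limit $(p,h)$ of a
subsequence satisfies $F=p\circ h$ and $h(z)=z+O(1)$. The map $h$ is
holomorphic for the complex structure pulled back by $F$, and proper of
degree $1$. So $(p,h)$ is the factorisation of $F$.
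\end{proof}

\end{document}
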